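# Smooth static solutions of the Einstein–Yang/Mills equations without spherical symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SU(2) Einstein–Yang/Mills equations in 3+1 dimensions have infinitely many globally smooth, static, asymptotically flat solutions that are not spherically symmetric. There is one for each sufficiently large winding number $n$. It is axially symmetric, its energy concentrates on a thin ring, and its mass is asymptotic to $1.735\ldots\,n/\log n$. Thus gravity can hold a closed Yang/Mills string in equilibrium against its own magnetic repulsion.

## 1

Static gravitational fields tend to be round. A static, asymptotically flat black hole with a connected regular horizon is spherically symmetric, both in vacuum and in Einstein–Maxwell theory [8]. So is a static perfect fluid star, under suitable conditions on the equation of state [10]. The Yang/Mills equations by themselves have no nontrivial static solutions of finite energy [4]. The coupled Einstein–Yang/Mills (EYM) equations do have such solutions. They were computed by Bartnik and McKinnon [2], and Smoller, Wasserman, Yau, and McLeod [13] gave the first existence proof. Infinitely many of them, and the corresponding black holes, were obtained in [11, 12, 3]. These theorems assume spherical symmetry and rest on ordinary differential equations.

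We prove here that the SU(2) EYM equations also have smooth, static, asymptotically flat solutions that are not spherically symmetric. (Kleihaus and Kunz [9] found such solutions numerically in 1997, for small winding numbers, and our ansatz is equivalent to theirs. The regularity of their solutions on the axis was debated in [7].) To our knowledge, no existence proof was known for any winding number $n>1$. For collisionless matter, nonspherical static solutions were obtained in [1] by perturbing spherical Newtonian ones. No such starting point is available here.

Our small parameter is $1/\log n$. For large $n$ the solution is a thin circular string, whose cross section is the flat-space Yang/Mills string found numerically by Gal'tsov, Davydov, and Volkov [5]. Gravity is not weak near the ring, and the balance of forces fixes both the radius and the redshift there. The method does not reach small $n$.

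We take generators of $\mathfrak{su}(2)$ with $[\tau_1,\tau_2]=\tau_3$ cyclically, and declare them orthonormal. In suitable units the EYM equations for a metric $\mathbf g$ and a connection $A$ with curvature $F$ are

$$R_{ij}=2\langle F_{ik},F_j{}^k\rangle-\tfrac12\langle F_{kl},F^{kl}\rangle\,\mathbf g_{ij},\qquad d_A{*F}=0. \tag{1}$$

## 2

Write a static metric as $-e^{2u}dt^2+g$ with $g=e^{-2u}h$, let $A$ be purely magnetic, and put $\mathbf b=*_hF$. Then (1) becomes

$$\Delta_hu=e^{2u}|\mathbf b|^2,\qquad \operatorname{Ric}_h=2\,du\otimes du-2e^{2u}\langle \mathbf b\otimes \mathbf b\rangle,\qquad d_A(e^{2u}\mathbf b)=0. \tag{2}$$

In cylindrical coordinates $(\rho,z,\varphi)$ we set

$$h=R^2\big(e^{2k}(d\rho^2+dz^2)+W^2d\varphi^2\big),\qquad A=-a\,\tau_3+\Lambda(\Phi_1\tau_1+\Phi_2\tau_2)\,d\varphi. \tag{3}$$

Here $R,\Lambda>0$ are constants. The functions $u$, $k$, $W=\rho w$, $\Phi=\Phi_1+i\Phi_2$ and the real 1-form $a$ live on the half-plane $\Pi=\{x=\rho+iz:\rho>0\}$. From now on differential operators are Euclidean, $\nabla^\perp=(-\partial_2,\partial_1)$, and we identify 1-forms with vector fields. Put $c=\Lambda/R$, $\varepsilon=1/\Lambda$, and

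$$D=\nabla-ia,\quad f=\operatorname{curl}a,\quad J=\operatorname{Im}(\bar\Phi D\Phi),\quad \alpha=e^{2u}/W,\quad\beta=We^{2u-2k},$$

$$P=c^2\alpha|D\Phi|^2,\qquad Q=c^2\varepsilon^2\beta f^2.$$

With $i,j\in\{\rho,z\}$, the nonzero components of $\operatorname{Ric}_h$ are

$$R_{\varphi\varphi}=-We^{-2k}\Delta W,\qquad R_{ij}=-\Delta k\,\delta_{ij}-W^{-1}\big(W_{ij}-W_ik_j-W_jk_i+\nabla W\cdot\nabla k\,\delta_{ij}\big).$$

Hence, off the axis, (2) is equivalent to the elliptic system

$$\Delta W=2Q,\qquad \operatorname{div}(W\nabla u)=P+Q,\qquad \Delta k=\frac{P-Q}{W}-|\nabla u|^2, \tag{4}$$

$$D^*(\alpha D\Phi)=0,\qquad \nabla^\perp(\varepsilon^2\beta f)+\alpha J=0, \tag{5}$$

together with the constraint

$$T_{ij}:=\big(Wu_iu_j+c^2\alpha\,D_i\Phi\cdot D_j\Phi+\tfrac12W_{ij}-W_{(i}k_{j)}\big)^\circ=0. \tag{6}$$

The circle denotes the trace-free part, and the dot is the real inner product on $\mathbb C$.

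For a nonsingular solution we need, on the axis,

$$k=\log w,\qquad \Lambda|\Phi|=n, \tag{7}$$

where the integer $n$ is the *winding number*. Asymptotic flatness requires $(u,w,k)\to(0,1,0)$ at infinity.

It will be easier to normalize $(u,w,k)=(0,1,0)$ at the point $x=1$, and to allow arbitrary limits $u_\infty,w_\infty,k_\infty$. Nothing is lost, because (4)–(6) are invariant under

$$(u,w,k,c,\varepsilon)\mapsto\big(u-u_\infty,\ w/w_\infty,\ k-k_\infty,\ ce^{u_\infty}/w_\infty,\ \varepsilon w_\infty e^{-k_\infty}\big). \tag{8}$$

After this substitution the constants in (3) are

$$R=\frac{e^{k_\infty-u_\infty}}{c\,\varepsilon},\qquad \Lambda=\frac{e^{k_\infty}}{\varepsilon w_\infty}. \tag{9}$$

Let $\sigma_*=1.915\ldots$ be the positive root of $\sigma=2\tanh\sigma$. Our main result is

**Theorem 1.** *For every sufficiently large integer $n$, the SU(2) EYM equations have a static solution of the form (3), with winding number $n$, that has the following properties.*

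(a) *The metric and, in a suitable gauge, the connection are smooth on all of $\mathbb R^4$.*

(b) *In Cartesian coordinates $X$, as $|X|\to\infty$,*

$$e^u=1-\frac M{|X|}+O(|X|^{-3/2}),\qquad g_{ij}=\Big(1+\frac{2M}{|X|}\Big)\delta_{ij}+O(|X|^{-3/2}),\qquad |F|=O(|X|^{-3}).$$

*The first two expansions may be differentiated once.*

(c) *Every Killing field of $(\mathbb R^3,g)$ is a multiple of $\partial_\varphi$.*

(d) *$\Phi$ vanishes on exactly one circle. As $n\to\infty$, its length is asymptotic to $2\pi n\coth\sigma_*$, the value of $e^u$ on it tends to $1/\cosh\sigma_*$, and the mass satisfies*

$$M\sim\frac{\pi\sigma_*}{\cosh\sigma_*}\,\frac n{\log n}.$$

In §3 we study the straight string. In §4 we treat (5), up to one multiplier, for slowly varying coefficients. In §5 we solve (4), up to one obstruction, for given $P$ and $Q$. A fixed point argument in §6 joins the two and removes the obstruction. In §7 a conservation law removes the multiplier and yields (6) and (7).

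## 3

Time plays no further role, so we use $(t,\theta)$ for polar coordinates in a plane with variable $y=y_1+iy_2$. With constant coefficients and $B=\operatorname{curl}a$, system (5) reads

$$D^*D\Phi=0,\qquad\nabla^\perp B+J=0. \tag{10}$$

**Theorem 2.** *System (10) has a smooth solution $\Phi_0=\psi(t)e^{i\theta}$, $a_0=(1-b(t))\,d\theta$, with $\psi(0)=0$, $b(0)=1$, $\psi'>0$, $b>0$, and $B_0=-b'/t>0$. The functions $b$, $B_0$, and $t\psi'-1$ decay exponentially, as do their derivatives.*

*Proof.* The equations are

$$(t\psi')'=b^2\psi/t,\qquad b'=-tB_0,\qquad B_0'=-\psi^2b/t.$$

Take the regular solution with $b(0)=B_0(0)=1$ and $\psi'(0)=p>0$. It depends continuously on $p$. As long as $b$ and $B_0$ are positive, we have $1-t^2/2\le b\le1$ and $\psi'>0$. The identity $(t^3(\psi/t)')'=-(1-b^2)\psi$ then gives $p(1-t^2/8)\le\psi/t\le p$.

It follows that $b$ vanishes before $B_0$ when $p$ is small, and $B_0$ before $b$ when $p$ is large. They cannot vanish together, since they solve a linear system. Both alternatives are open in $p$, so for some $p$ both functions stay positive for all $t$.

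For this $p$ we have $\int\psi^2b\,dt/t\le1$, so $b\to0$. The maximum principle for $b''-b'/t=\psi^2b$ gives exponential decay. Hence $B_0\to0$ and $t\psi'$ tends to a positive limit, both exponentially. The scaling $(\psi,b)\mapsto(l\psi(lt),b(lt))$ makes this limit $1$. ∎

Fix a smooth function $\chi(t)$ with values in $[0,1]$, equal to $1$ for $t\le\frac12$ and to $0$ for $t\ge1$. Put $Z=\chi\,\partial_1B_0$, so that $\int Z\,\partial_1B_0>0$ and $\int ZB_0=0$. All fields below are symmetric under $y\mapsto\bar y$, in the sense that $\Phi$ goes to $\bar\Phi$ and $a$ to $-a$.

**Theorem 3.** *Let $(\dot\Phi,\dot a,\dot\mu)$ be a symmetric solution of the linearization at $(\Phi_0,a_0,0)$ of*

$$D^*D\Phi=0,\qquad \nabla^\perp(B-\mu Z)+J=0,$$

*with $\dot\Phi\in C^1$ and with $\dot a$ and $\dot B=\operatorname{curl}\dot a$ Lipschitz. Suppose that $\dot\Psi=e^{-i\theta}\dot\Phi$ is bounded, and that $\nabla\dot\Psi=O(t^{-2})$ and $\dot a,\dot B=O(t^{-10})$ at infinity. Then $\dot\mu=0$ and $\dot B$ is a multiple of $\partial_1B_0$.*

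We compare Fourier modes with a positive translation mode, as Gustafson and Sigal [6] did for vortices with a Higgs potential.

*Proof.* The translation mode $(D_1\Phi_0,\,B_0\,dy_2,\,0)$ satisfies all the hypotheses. Pair the equations with it and integrate by parts. The boundary terms vanish, so $\dot\mu\int Z\,\partial_1B_0=0$, and $\dot\mu=0$.

By symmetry $\dot\Phi(0)$ is real. After subtracting a multiple of the translation mode, we may assume $\dot\Phi(0)=0$, and we must prove $\dot B=0$. For $t>0$ put

$$G=\operatorname{Re}\dot\Psi,\qquad \xi=\nabla(\operatorname{Im}\dot\Psi/\psi)-\dot a,\qquad Y=-\xi(\partial_\theta),\qquad v_0=b\,d\theta.$$

The linearized equations give

$$-\Delta G+|v_0|^2G+2\psi\,v_0\cdot\xi=0,\qquad\nabla^\perp\dot B+\psi^2\xi+2\psi Gv_0=0,\qquad\dot B=-\operatorname{curl}\xi.$$

The functions $G,Y,\dot B$ are even in $\theta$. We use the same letters for their coefficients of $\cos j\theta$. Eliminating the radial component of $\xi$, we find $\dot B=p_jY'$, where $p_j=t\psi^2/(j^2+t^2\psi^2)$, and

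$$-(tG')'+\frac{j^2+b^2}tG=\frac{2\psi b}tY,\qquad-(p_jY')'+\frac{\psi^2}tY=\frac{2\psi b}tG. \tag{11}$$

The associated quadratic form is

$$I_j(G,Y)=\int_0^\infty\Big(tG'^2+p_jY'^2+\frac{(j^2+b^2)G^2+\psi^2Y^2-4\psi bGY}t\Big)dt.$$

Since $\dot\Phi(0)=0$, both $G$ and $Y$ are bounded, and $Y=O(t)$ if $j=0$. Thus $tG^2+p_jY^2=O(t)$. For logarithmic cutoffs $\zeta$ exhausting $(0,\infty)$ we therefore have

$$I_j(\zeta G,\zeta Y)=\int\zeta'^2(tG^2+p_jY^2)\,dt\to0. \tag{12}$$

For $j=0$ and $j=1$, scaling and translation provide positive solutions of (11):

$$(G_0,Y_0)=((t\psi)',\,-tb'),\qquad(G_1,Y_1)=(\psi',\ b/t-b').$$

For these $j$, and for compactly supported arguments, integration by parts gives

$$I_j(G,Y)=\int\Big(tG_j^2\,(G/G_j)'^{\,2}+p_jY_j^2\,(Y/Y_j)'^{\,2}+\frac{2\psi b}tG_jY_j\,(G/G_j-Y/Y_j)^2\Big)dt.$$

By (12), our solution is a multiple of $(G_j,Y_j)$. It vanishes, because $G_0$ and $Y_1$ are unbounded.

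For $j\ge2$, the inequalities $j^2p_j\ge p_1$ and $b\le1$ give, for compactly supported arguments,

$$I_j(G,jY)\ge I_1(G,Y)+(j-1)^2\int(G^2+\psi^2Y^2)\,\frac{dt}t.$$

Since $I_1\ge0$, (12) shows that these modes vanish too. ∎

## 4

Let $\varepsilon=e^{-L}$ be small. The conformal map

$$y=\frac2\varepsilon\,\frac{x-1}{x+1}$$

takes $\Pi$ onto the disc $\Omega=\{t<2/\varepsilon\}$. With $\langle y\rangle=(1+t^2)^{1/2}$, we use the weights

$$r=|x+1|,\quad s=(|x-1|^2+\varepsilon^2)^{1/2},\quad\nu=1-\frac{\varepsilon^2t^2}4=\frac{4\rho}{r^2},\quad q=\frac\nu{\langle y\rangle},\quad\ell=\nu\langle y\rangle.$$

Constants implied by $\lesssim$, $\asymp$, and $O$ are independent of $\varepsilon$ and of the data, unless we say otherwise. We have $|dy/dx|=4/(\varepsilon r^2)$ and $\langle y\rangle\asymp s/(\varepsilon r)$. Interior estimates are applied on discs of radius a small multiple of $\ell$; in the variable $x$ this radius is comparable to $s\rho/r$. In this section derivatives refer to $y$ unless marked otherwise.

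Write $\alpha=e^\omega/\rho$ and $\beta=\rho e^\kappa$. If $f\,d\rho\wedge dz=B\,dy_1\wedge dy_2$, then

$$\varepsilon^2\beta f=\gamma B,\qquad\gamma=\nu^2e^\kappa/\rho.$$

Call a pair of $C^1$ functions $(\omega,\kappa)$, even in $y_2$, *admissible* if

$$\omega(0)=\kappa(0)=0,\qquad\omega\ge-1,\qquad\langle y\rangle(|\nabla\omega|+|\nabla\kappa|)+\ell^2|\Delta\kappa|\le\delta:=L^{-2/3}. \tag{13}$$

Then $e^{|\omega|+|\kappa|}\lesssim\langle y\rangle^{1/10}$ and $|\nabla\log\alpha|+|\nabla\log\gamma|\lesssim1/\ell$. Note also that $\nu\lesssim\rho\lesssim1/\nu$. We write $\omega(t)$ for the value of $\omega$ at the real point $y=t$, and $\omega_1=\omega(1/\varepsilon)$.

Let $\mathcal X$ be the space of Lipschitz functions on $\mathbb R^2$, even in $y_2$, with norm $\sup\langle y\rangle^{20}(|\hat B|+|\nabla\hat B|)$. Let $\mathcal B$ be the closed ball of radius $d$ about $(B_0,0)$ in $\mathcal X\times\mathbb R$. To $\hat B$ we associate $B=\nu^{20}\hat B$, extended by zero outside $\Omega$, and we define $f_B$ by $f_B\,d\rho\wedge dz=B\,dy_1\wedge dy_2$.

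**Theorem 4.** *There is a constant $C_0$ for which the following holds when $d$ is small and $\varepsilon\le\varepsilon_0(d)$. To every admissible $(\omega,\kappa)$ and every $(\hat B,\mu)\in\mathcal B$ one can assign symmetric fields $(\Phi,a)$, a number $\lambda>0$, and a point $\mathcal N(\hat B,\mu)\in\mathcal B$, with these properties.*

(a) $\alpha|D_x\Phi|^2\le C_0\,\rho s^{-2}r^{-4}$ *and* $\varepsilon^2\beta f_B^2\le C_0\,\varepsilon\rho s^{-3}r^{-3}$.

(b) *For $1\le t_1\le1/\varepsilon$,*

$$\int_{t<t_1}\alpha|D\Phi|^2=2\pi\int_1^{t_1}e^{-\omega(t)}\frac{dt}t+O(\sqrt L),\qquad\lambda=\int_1^{1/\varepsilon}e^{-\omega(t)}\frac{dt}t+O(1).$$

(c) *$\Phi$ has exactly one zero, and it lies in $t<\frac12$. For $t\ge1$ write $\Phi=e^{i\theta}\Psi$ and $a=d\theta-v$. Then $|v|+\ell|\nabla v|\lesssim q^{18}$. For $t\ge1/\varepsilon$ we have $|\Psi-\lambda|+\rho|\nabla_x\Psi|\lesssim\rho^2r^{-3}$.*

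(d) *$\mathcal N$ takes values in a fixed compact set. The objects $\mathcal N$, $\lambda$, $|D_x\Phi|$ depend continuously on $(\varepsilon,\omega,\kappa,\hat B,\mu)$, where functions on $\Pi$ carry the topology of locally uniform convergence.*

(e) *If $\mathcal N(\hat B,\mu)=(\hat B,\mu)$, then $\operatorname{curl}a=B$ and*

$$D^*(\alpha D\Phi)=0,\qquad\nabla^\perp H+\alpha J=0,\qquad H=\gamma(B-\mu Z). \tag{14}$$

*Proof.* We carry out the construction for $\varepsilon=0$ as well. In that case $\Omega=\mathbb R^2$, $\alpha=\gamma=\nu=1$, $\omega=0$, and statements about $t\gtrsim1/\varepsilon$ are omitted.

*Step 1. The connection.* Let $\Theta(\theta)=\int_0^\infty B\,t\,dt$, let $\bar\Theta$ be its mean, and let $\Theta_1(\theta)=\int_0^\theta(\Theta-\bar\Theta)$. Define

$$a=\Big(\int_0^tB\,t'dt'\Big)d\theta+(1-\chi)(1-\bar\Theta)\,d\theta-d\big((1-\chi)\Theta_1\big).$$

This form is Lipschitz and affine in $\hat B$, and $\operatorname{curl}a=B$ whenever $\int B=2\pi$. For $t\ge1$ we have $v=(\int_t^\infty B\,t'dt')\,d\theta$, which gives the bound on $v$ in (c). If $\varepsilon=0$ and $\hat B=B_0$, then $a=a_0$.

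*Step 2. The field $\Phi$.* Put $\chi_*(t)=(1-\chi(t/2))\,\chi(\varepsilon t)$ and

$$\psi_*(t)=\int_0^t\chi_*(t')e^{-\omega(t')}\frac{dt'}{t'},\qquad\Phi_*=\psi_*e^{i\theta},\qquad\lambda=\psi_*(1/\varepsilon).$$

We solve $D^*(\alpha D\Phi)=0$ with $\Phi-\Phi_*$ in the completion of $C_c^\infty(\Omega)$ under $\|\eta\|^2=\int\alpha|D\eta|^2$. This norm controls $\eta$ in three ways:

$$\int_{t<2}|\eta|^2\lesssim\|\eta\|^2,\qquad\int_0^{2\pi}|\eta(te^{i\theta})|^2d\theta\lesssim(1+\psi_*(t))\|\eta\|^2\quad\big(1\le t\le\tfrac3{2\varepsilon}\big),$$

$$\int_{t>1/(2\varepsilon)}\rho^{-3}|\eta|^2\,d\rho\,dz\lesssim e^{-\omega_1}\|\eta\|^2. \tag{15}$$

The first inequality holds because $a$ is uniformly close to $a_0$ on $t<2$, and $a_0$ has no nonzero parallel section there. The second follows by radial integration of $|\nabla|\eta||\le|D\eta|$ and Cauchy–Schwarz. The third is the Hardy–Poincaré inequality on $\Pi$ minus a fixed disc, where $\omega=\omega_1+O(\delta)$. Together they imply $\int\alpha q^{10}|\eta|^2\lesssim\|\eta\|^2$, which controls all terms containing $v$.

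Now $\alpha\nabla\psi_*=\chi_*y/t^2+\mathbf e$, where $\mathbf e$ is supported in $1\le t\le1/\varepsilon$ and $|\mathbf e|\lesssim(\delta+\varepsilon t)/t$. Hence

$$\int|\mathbf e|^2/\alpha\lesssim\delta^2L+1\lesssim1.$$

The divergence of $\chi_*y/t^2$ is $\chi_*'/t$, and it defines a bounded functional by the first and third inequalities. The Lax–Milgram lemma therefore gives a unique $\Phi$, with

$$\|\Phi-\Phi_*\|\lesssim1. \tag{16}$$

Since $\|\Phi_*\|\lesssim\sqrt L$, part (b) follows by computing the energy of $\Phi_*$.

By (16) and $\omega\ge-1$, the energy of $\Phi$ on each dyadic annulus is $O(1)$. Apply interior estimates to $\Phi$ on $t<2$, and elsewhere to $\Psi$ minus its local mean. For $t\le1/\varepsilon$ this gives

$$\alpha|D\Phi|^2\lesssim\langle y\rangle^{-2},\qquad|\Phi-\Phi_*|\lesssim(1+\psi_*)^{1/2}. \tag{17}$$

With (15), it also gives $|\Psi-\lambda|\lesssim e^{-\omega_1/2}$ on the circle $t=1/\varepsilon$.

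Outside this circle we use the variable $x$. Kato's inequality and the bound on $v$ give

$$-\alpha^{-1}\operatorname{div}_x(\alpha\nabla_x|\Psi-\lambda|)\lesssim\lambda q^{17}\rho^{-2}\lesssim e^{-\omega_1/2}\rho r^{-5}.$$

A direct computation gives

$$-\alpha^{-1}\operatorname{div}_x\big(\alpha\nabla_x(\rho^2r^{-3})\big)=(9+O(\delta))\,\rho r^{-5}.$$

The weak maximum principle in the energy space, followed by interior estimates, yields

$$|\Psi-\lambda|+\rho|\nabla_x\Psi|\lesssim e^{-\omega_1/2}\rho^2r^{-3}\qquad(t\ge1/\varepsilon). \tag{18}$$

The first bound in (a) follows from (17) and (18). The second follows from $\varepsilon^2\beta f_B^2=16\gamma B^2/(\varepsilon^2r^4)$ and $\gamma\lesssim\nu\langle y\rangle$.

Suppose that $\varepsilon=0$, and let $\Phi$ be any solution with $D(\Phi-\Phi_*)\in L^2$. Near infinity, $\Psi-\log t$ has finite Dirichlet integral and Laplacian $O(t^{-10})$. By inversion in the unit circle, it is bounded and has gradient $O(t^{-2})$. Integration by parts then shows that such a solution is unique. In particular $\Phi=\Phi_0$ when $\hat B=B_0$.

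Uniqueness and the uniform bounds have the following consequence. If $\varepsilon_i\to0$ and $\hat B_i\to\hat B$ locally uniformly, then $\Phi_i$ converges in $C^{1,1/2}_{\rm loc}$ to the solution for $\varepsilon=0$ and $\hat B$. So for small $d$ and $\varepsilon$, $\Phi$ is $C^1$-close to $\Phi_0$ on any prescribed disc. Outside a large fixed disc, (17) and (18) give $|\Phi|\ge1$. Thus $|\Phi|\gtrsim1$ for $t\ge\frac12$, and $\Phi$ has one zero, of degree one. This completes (c).

*Step 3. A new magnetic field.* Put $m=\alpha^{-1}(|\Phi|^2+\chi)^{-1}$. By the Lax–Milgram lemma, in the corresponding completion of $C_c^\infty(\Omega)$, solve

$$-\operatorname{div}(m\nabla H)+H/\gamma=\operatorname{curl}(a+m\alpha J)-\mu Z. \tag{19}$$

For $t\ge1$ we have $a+m\alpha J=d\arg\Phi$. The right side is therefore supported in $t\le1$ and has total integral $2\pi$. The field $a+m\alpha J$ is locally bounded in $C^{1/2}$, so $H$ is bounded in $C^{1,1/2}$ on each fixed disc.

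By Step 2,

$$|\nabla\log m|\lesssim1/\ell,\qquad\langle y\rangle\lesssim\frac{\ell^2}{m\gamma}=\langle y\rangle^2e^{\omega-\kappa}(|\Phi|^2+\chi)\lesssim\langle y\rangle^3.$$

Since $\ell|\nabla q|+\ell^2|\nabla^2q|\lesssim q$, the function $q^{60}$ is a supersolution outside a fixed disc. Hence $|H|\lesssim q^{60}$, and interior estimates give

$$\ell|\nabla H|+\ell^{3/2}[\nabla H]_{1/2}\lesssim q^{57}.$$

Integrating (19), we obtain

$$\int(H/\gamma+\mu Z)=2\pi. \tag{20}$$

Define

$$\mathcal T_\varepsilon(\hat B,\mu)=\Big(\nu^{-20}(H/\gamma+\mu Z),\ \ \mu+\int Z\hat B\Big),$$

extending the first component by zero. Condition (13) bounds $\kappa$ in $C^{1,1/2}$ on the scale $\ell$, modulo constants, and $1/\gamma\lesssim q^{-3}$. The first component is therefore $O(q^{30})$ in $C^{1,1/2}$, and so lies in a fixed compact subset of $\mathcal X$.

Decaying solutions of (19) are unique. Passing to subsequences as in Step 2, we conclude that

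$$\mathcal T_\varepsilon\to\mathcal T_0\quad\text{as }\varepsilon\to0,\ \text{ uniformly in }(\hat B,\mu)\in\mathcal B\text{ and in admissible }(\omega,\kappa). \tag{21}$$

The same argument gives the continuity of $\mathcal T_\varepsilon$, $\lambda$, and $|D_x\Phi|$ in the sense of (d). Here (18) ensures that limits of $\Phi-\Phi_*$ lie in the energy space.

*Step 4. Fixed points.* At a fixed point of $\mathcal T_\varepsilon$, with $\varepsilon>0$, we have $B=H/\gamma+\mu Z$. By (20), $\operatorname{curl}a=B$. Put $E=\nabla^\perp H+\alpha J$. The equation for $\Phi$ gives $\operatorname{div}E=0$, and (19) gives $\operatorname{curl}(mE)=0$. Write $mE=\nabla\Gamma$.

In the variable $x$, with constants depending on $\varepsilon$, we have $|E|\le Cr^{-3}$ and $|\nabla\Gamma|\le C\rho r^{-3}$. Thus $\Gamma$ is bounded and is constant on the axis, and we may take that constant to be zero. Then $\int m|E|^2=\int E\cdot\nabla\Gamma=0$. This proves (14).

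*Step 5. The map $\mathcal N$.* The point $e_0=(B_0,0)$ is fixed by $\mathcal T_0$. We claim that $\mathcal T_0$ is differentiable there.

By the argument of Step 2, the inverse of $D^*D$ for $a_0$ maps sources of size $O(\langle y\rangle^{-10})$ boundedly into the space with norm

$$\|\eta\|_{C^{1,1/2}(t\le2)}+\sup_{t\ge1}\big(|\eta|+t^2|\nabla(e^{-i\theta}\eta)|\big).$$

Both $a-a_0$ and its gradient are $O(\|\hat B-B_0\|\langle y\rangle^{-18})$. A Neumann series shows that $\Phi-\Phi_0$ is analytic in $\hat B$, with values in this space. Hence $m/m_0$ is analytic with values in $W^{1,\infty}$, and $a+mJ$ with values in $C^{1/2}(t\le2)$.

The estimates of Step 3 allow any exponent in place of $60$, as well as an additional rapidly decreasing source. Apply them first to the solution $\dot H$ of the linearized equation, and then to $H-B_0-\dot H$. The source for the latter is the quadratic remainder of the right side of (19), plus

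$$\operatorname{div}\big((m-m_0-\dot m)\nabla B_0+(m-m_0)\nabla\dot H\big).$$

This is of second order and rapidly decreasing, which proves the claim. The derivative $K$ is compact, because $\mathcal T_0$ is a compact map.

Next suppose that $K(\dot B,\dot\mu)=(\dot B,\dot\mu)$. Then $\dot B=\dot H+\dot\mu Z$ and $\int Z\dot B=0$. By (20), $\int\dot B=0$, so $\operatorname{curl}\dot a=\dot B$. As in Step 4, the field $\dot E=\nabla^\perp\dot H+\dot J$ is divergence free, and $m_0\dot E=\nabla\Gamma$. At infinity, after adjusting a constant,

$$\Gamma=\operatorname{Im}\dot\Psi/\psi+O(t^{-5})=O(1/\log t),\qquad\dot E=O(1/t).$$

Integration by parts again gives $\dot E=0$. Theorem 3 now applies, and together with $\int Z\dot B=0$ it gives $(\dot B,\dot\mu)=0$.

Thus $I-K$ is invertible. For $e\in\mathcal B$ set

$$\mathcal N(e)=e_0+(I-K)^{-1}\big(\mathcal T_\varepsilon(e)-e_0-K(e-e_0)\big).$$

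By differentiability and (21), $\mathcal N$ maps $\mathcal B$ into itself if first $d$ and then $\varepsilon$ is chosen small. It has the same fixed points as $\mathcal T_\varepsilon$. This proves (d) and (e). ∎

We fix $d$, taking it so small that $\int\hat B\,\partial_1Z$ is bounded away from zero on $\mathcal B$.

## 5

We return to the variable $x$. Suppose that $P$ and $Q$ are measurable, even in $z$, and satisfy

$$0\le P\le9C_0L^{-2}\rho s^{-2}r^{-4},\qquad0\le Q\le9C_0L^{-2}\varepsilon\rho s^{-3}r^{-3}. \tag{22}$$

Fix $\Xi\in C_c^\infty(\Pi)$, even in $z$, with $\int\Xi=1$.

**Theorem 5.** *For large $L$ there are functions $u,w,k\in C^{1,1/2}_{\rm loc}(\mathbb R^2)$, even in $\rho$ and $z$ and equal to $0,1,0$ at $x=1$, that solve the first two equations of (4) and, in $\Pi$,*

$$\Delta k=\frac{P-Q}W-|\nabla u|^2-\frac{2\pi\mathcal D}L\,\Xi,\qquad\mathcal D:=\frac L{2\pi}\int_\Pi\Big(\frac{P-Q}W-|\nabla u|^2\Big). \tag{23}$$

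*They satisfy*

$$|\nabla w|\lesssim\frac1{L^2sr^2},\qquad|\nabla u|+|\nabla k|\lesssim\frac1{Lsr}. \tag{24}$$

*At infinity, $\nabla k$ and $\nabla(u+M_0/|x|)$ are $O(r^{-5/2})$ for some constant $M_0$. The pair $\omega=2u-\log w$, $\kappa=2u-2k+\log w$ is admissible.*

*Proof.* The operator $\Delta_j=\Delta+(j/\rho)\partial_\rho$ is the Laplacian of $\mathbb R^{j+2}$ on axially symmetric functions. The first two equations are

$$\Delta_2w=2Q/\rho,\qquad\Delta_1u=(P+Q)/W-\nabla\log w\cdot\nabla u. \tag{25}$$

We solve $\Delta_jU=S$ by the Newtonian potential plus a constant. For $x,x'$ near $1$, the gradient of the kernel, integrated over the orbits, is $O(|x-x'|^{-1})$. This and the usual expansion at infinity give the following bounds.

- If $j=2$ and $|S|\le\varepsilon s^{-3}r^{-3}$, then $|\nabla U|\lesssim1/(sr^2)$.
- If $j=1$ and $|S|\le s^{-2}r^{-2}$, then $|\nabla U|\lesssim L/(sr)$. At infinity, $\nabla U$ differs from the gradient of a multiple of $1/|x|$ by $O(Lr^{-5/2})$.
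- If $j=0$ and $|S|\le s^{-2}r^{-2}$, replace $S$ by $S-(\int_\Pi S)\Xi$, extended evenly in $\rho$. Then $|\nabla U|\lesssim L/(sr)$. The total mass and the dipole moment vanish, so $\nabla U=O(Lr^{-5/2})$ at infinity.

The first bound gives $w$, and $w=1+O(1/L)$. By the second, the last term in (25) defines an operator of norm $O(1/L)$ for the norm $\sup sr|\nabla u|$. This gives $u$, uniquely. The third gives $k$.

In particular $u$ and $k$ are $O(1)$, and all three functions have limits at infinity. By (24) and the equations, the left side of the last inequality in (13) is $O(1/L)$.

It remains to show that $\omega\ge-1$. Let $\bar u(\varrho)$ be the mean of $u$ on the circle $|x-1|=\varrho\le\frac12$. On the enclosed disc, $W=1+O(L^{-1}+s)$ and

$$\Delta u=(P+Q)/W+O(L^{-3}s^{-2}+L^{-1}s^{-1}).$$

Since $\int Q\lesssim L^{-2}$, we get

$$\varrho\,\bar u'(\varrho)=\frac1{2\pi}\int_{|x-1|<\varrho}P+O(L^{-2}+\varrho L^{-1}). \tag{26}$$

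By (24), $u$ oscillates by $O(1/L)$ on each circle, on $|x-1|\le\varepsilon$, and on $|x-1|\ge\frac12$. Integrating (26) and using $P\ge0$, we find $u\ge-C/L$. ∎

## 6

Fix a large integer $n$. The unknowns of our fixed point problem are

$$L\in[\tfrac12\log n,\,2\log n],\qquad\sigma\in[1,3],\qquad(\hat B,\mu)\in\mathcal B,$$

and two functions $\hat P,\hat Q:\Pi\to[0,1]$, even in $z$, with the weak-* topology of $L^\infty$. Put $\varepsilon=e^{-L}$ and $c=\sigma/L$. Let $P,Q$ be the products of $\hat P,\hat Q$ with the upper bounds in (22).

Theorem 5 produces $u,w,k$ and $\mathcal D$. Theorem 4 then produces $\Phi,a,\lambda$. Set

$$n'=\frac{\lambda e^{k_\infty}}{\varepsilon w_\infty}.$$

We define new values of the unknowns as follows.

- The new $\hat P,\hat Q$ are $c^2\alpha|D_x\Phi|^2$ and $c^2\varepsilon^2\beta f_B^2$, divided by the bounds in (22). They lie in $[0,1]$ by Theorem 4(a).
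- The new $(\hat B,\mu)$ is $\mathcal N(\hat B,\mu)$.
- The new $\sigma$ and $L$ are the points of their intervals nearest to $\sigma+\mathcal D$ and $L+\log(n/n')$, respectively.

This is a self-map of a closed convex set, and its image is relatively compact. It is also continuous. Indeed, if the unknowns converge, then the bounds and uniqueness in §5 make $u,w,k$ converge uniformly and in $C^1_{\rm loc}$. The same bounds make $\mathcal D$ converge, and Theorem 4(d) does the rest. The Schauder–Tychonoff theorem provides a fixed point. There $f=f_B$, equations (14) hold, and $P,Q$ are the quantities defined in §2.

**Theorem 6.** *For large $n$, every fixed point has $\mathcal D=0$ and $n'=n$. As $n\to\infty$,*

$$\sigma\to\sigma_*,\quad\frac L{\log n}\to1,\quad e^{u_\infty}\to\cosh\sigma_*,\quad c\lambda\to\tanh\sigma_*,\quad\frac L{2\pi}\int(P+Q)\to\sigma_*\tanh\sigma_*.$$

*Proof.* Take any sequence of fixed points with $n\to\infty$, and pass to a subsequence on which $\sigma$ converges. We denote the limit by $\sigma$ too. For $0\le\tau\le1$ put $U_n(\tau)=\bar u(\frac12\varepsilon^{1-\tau})$. By (24), these functions are uniformly Lipschitz, $U_n(0)\to0$, and $\omega(\varepsilon^{-\tau})=2U_n(\tau)+O(1/L)$.

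A disc $|x-1|<\varrho$ and the corresponding disc in $y$ differ by a bounded number of dyadic annuli, each of which contributes $O(L^{-2})$ to $\int P$. Thus Theorem 4(b) gives

$$\frac L{2\pi}\int_{|x-1|<\varepsilon^{1-\tau}/2}P=\sigma^2\int_0^\tau e^{-2U_n}+o(1). \tag{27}$$

By (26), $U_n'(\tau)$ differs from this by $O(L^{-1}+\varepsilon^{1-\tau})$. Every limit $U$ of the $U_n$ therefore solves

$$U''=\sigma^2e^{-2U},\qquad U(0)=U'(0)=0.$$

Hence $U_n\to U=\log\cosh\sigma\tau$. It follows that

$$u_\infty\to\log\cosh\sigma,\qquad c\lambda\to\sigma\int_0^1e^{-2U}=\tanh\sigma,\qquad\frac L{2\pi}\int(P+Q)\to\sigma\tanh\sigma.$$

By (27), the measure $(L/2\pi)P\,d\rho\,dz$, viewed in the variable $\tau$, tends to $U''d\tau$. The equation for $u$ then gives

$$\frac L{2\pi}\int W|\nabla u|^2=\frac L{2\pi}\int(u_\infty-u)(P+Q)\to\int_0^1(U(1)-U)U''=\int_0^1U'^2=\sigma^2-\sigma\tanh\sigma.$$

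By (22) and (24), replacing $W$ by $1$ changes $\int W|\nabla u|^2$ and $\int(P-Q)/W$ by only $O(L^{-2})$. Consequently

$$\mathcal D\to2\sigma\tanh\sigma-\sigma^2. \tag{28}$$

This limit is positive at $\sigma=1$ and negative at $\sigma=3$. For large $n$ neither endpoint can be fixed. So $\mathcal D=0$, and (28) forces $\sigma\to\sigma_*$.

Finally, $\log n'=L+\log L+O(1)$. Thus $n'<n$ at the left endpoint of the interval for $L$, and $n'>n$ at the right endpoint. Again neither can be fixed. Hence $n'=n$ and $L\sim\log n$. ∎

## 7

We now prove Theorem 1. Fix a large $n$ and a fixed point. Equations (4) and (14) hold, and elliptic regularity in local Coulomb gauges shows that the solution is smooth in $\Pi$. Until we come to part (c), constants may depend on $n$.

We first show that $\mu=0$ and that (6) holds. From the equations and $[D_\rho,D_z]=-if$, we compute

$$\begin{aligned}
\partial_i(Wu_iu_j)^\circ&=(P+Q)u_j-\tfrac12W_j|\nabla u|^2,\\
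\partial_i(c^2\alpha D_i\Phi\cdot D_j\Phi)^\circ&=-c^2fH_j-P\big(u_j-W_j/(2W)\big),\\
\partial_i\big(\tfrac12W_{ij}-W_{(i}k_{j)}\big)^\circ&=\tfrac12Q_j-Qk_j-\tfrac12W_j\Delta k.
\end{aligned}$$

Moreover $H=\varepsilon^2\beta f-\mu\gamma Z$, and

$$c^2f\,\partial_j(\varepsilon^2\beta f)=\tfrac12Q_j+Q\big(u_j-k_j+W_j/(2W)\big).$$

Adding, and using the equation for $k$, we obtain

$$\partial_iT_{ij}=c^2\mu f\,\partial_j(\gamma Z). \tag{29}$$

Since $B=\nu^{20}\hat B$, the odd extension of $Q$ across the axis is Lipschitz, and it is $O(r^{-10})$ together with its gradient. Hence $W$, which is odd in $\rho$, is of class $C^2$. By (24), $W-w_\infty\rho=O(r^{-1})$, so $\nabla^2W=O(r^{-3})$. Therefore $T$ is continuous up to the axis and is $O(r^{-5/2})$ at infinity. By parity,

$$T_{\rho\rho}=0,\qquad T_{\rho z}=\tfrac12(w_z-wk_z)\qquad\text{on }\rho=0. \tag{30}$$

Integrating the $\rho$-component of (29) over $\Pi$ gives

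$$0=\mu\int B\,\varepsilon\partial_\rho(\gamma Z)\,dy_1dy_2.$$

As $n\to\infty$, the integral differs from $\int\hat B\,\partial_1Z$ by $o(1)$. By our choice of $d$, it follows that $\mu=0$. Thus (5) holds.

Now $T$ is symmetric, trace free, and divergence free, so $T_{\rho\rho}-iT_{\rho z}$ is holomorphic. Its real part vanishes on the axis, and it tends to zero at infinity. Hence $T=0$, which is (6). By (30), $k-\log w$ is constant on the axis, with value $k_\infty-\log w_\infty$. Make the substitution (8). Then $k=\log w$ on the axis, and $\Lambda\lambda=n'=n$. This is (7).

*Proof of* (a). In the region $t>1$, a rotation about $\tau_3$ through the angle $\theta$ brings the connection to the form

$$n\tau_1d\varphi+A',\qquad A'=v\,\tau_3+\Lambda\big((\Psi_1-\lambda)\tau_1+\Psi_2\tau_2\big)d\varphi.$$

By Theorem 4(c), $A'=O(\rho)$ and $\nabla A'=O(1)$ near the axis. A rotation about $\tau_1$ through the angle $n\varphi$ is single valued and removes the first term. The resulting connection is Lipschitz across the axis. We obtain a connection on an SO(3) bundle over $\mathbb R^3$. That bundle is trivial, so we may regard it as an SU(2) connection. Its curvature is bounded and the axis has codimension two, so the Yang/Mills equation holds weakly on $\mathbb R^3$.

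Suppose that the even functions $u,w,k$ are of class $C^{j,1/2}$, as they are for $j=1$. We have

$$h=R^2\big(e^{2k}h_{\rm Eucl}+(w^2-e^{2k})\rho^2d\varphi^2\big),$$

and $w^2-e^{2k}$ is even in $\rho$ and vanishes on the axis. Taylor expansion there shows that $u$ and $h$ are $C^{j,1/2}$ on $\mathbb R^3$.

By Uhlenbeck's theorem [14], a $W^{1,p}$ connection has a Coulomb gauge on sufficiently small balls. In this gauge the Yang/Mills equation is elliptic, and Schauder theory gives $F\in C^{j-1,1/2}$. On a plane through the axis, $P/W$ and $Q/W$ are $R^2e^{2u+2k}$ times the squared norms of the tangential and normal parts of $\mathbf b$. They are therefore even and of class $C^{j-1,1/2}$. By (25) and the equation for $k$, the functions $u,w,k$ are of class $C^{j+1,1/2}$. Induction proves smoothness, and (1) holds on the axis by continuity.

*Proof of* (b) *and* (d). Take $X=R(\rho\cos\varphi,\rho\sin\varphi,z)$. The expansions of the metric follow from Theorem 5 and (7), with $M=RM_0$. Also $|F|^2\le C(P+Q)/W=O(r^{-6})$.

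In the rest of the proof, $u,w,k,c,\varepsilon,P,Q$ again denote the quantities before the substitution (8). Integrating the equation for $u$, and using (9), we find

$$M=\frac R{2w_\infty}\int_\Pi(P+Q),\qquad R=\frac{n\,w_\infty e^{-u_\infty}}{c\lambda}\sim\frac n{\sinh\sigma_*}.$$

Theorem 6 now gives the asymptotic formula for $M$. The zero of $\Phi$ lies within $O(\varepsilon)$ of $x=1$, where $u=0$ and $W=1$. The normalized lapse there is therefore asymptotic to $e^{-u_\infty}\to1/\cosh\sigma_*$. The length of the circle is asymptotic to $2\pi Re^{u_\infty}\sim2\pi n\coth\sigma_*$.

*Proof of* (c). By the Hamiltonian constraint, the scalar curvature of $g$ is comparable to $R^{-2}(P+Q)/W$, uniformly in $n$. It is $\gtrsim(RL\varepsilon)^{-2}$ at $x=1$, and $\lesssim(RLs)^{-2}$ everywhere. For large $n$, the set $\Sigma$ of its maximum points is thus nonempty, compact, and disjoint from the axis.

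The metric $g$ is complete, so its Killing fields generate a connected isometry group $\mathcal G$. This group preserves $\Sigma$ and is therefore compact. A torus in $\mathcal G$ that contains the axial rotations preserves the axis. Being compact and connected, it fixes the axis pointwise, and so it acts faithfully on a normal plane. Hence the axial rotations form a maximal torus.

If $\dim\mathcal G>1$, then $\mathcal G$ is SU(2) or SO(3). The orbit of a point of $\Sigma$ is compact, so it is not open in $\mathbb R^3$, and the isotropy group contains a circle. That circle is conjugate to the axial rotations, so the orbit meets the axis. This is impossible, because the orbit lies in $\Sigma$. Hence $\dim\mathcal G=1$, and Theorem 1 is proved. ∎
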